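\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Swl}{Swl}

\title{Topological disks in simply connected 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider knots in the boundary of a compact, simply connected $4$-manifold $X$. We show that every such knot bounds a topologically embedded disk in $X$, in any prescribed homotopy class, and that the disk can be taken to be locally flat away from a single circle. Likewise, every class in $H_2(X)$ is represented by an embedded sphere, and every compact $4$-manifold homotopy equivalent to $S^2$ has a topological spine. The proof combines handle theory with the theory of decomposition spaces.
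\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In the $4$-ball, coning provides each boundary knot with a piecewise-linear (PL) disk, which need not be locally flat at its vertex. Zeeman \cite{Zeeman} predicted that other contractible $4$-manifolds would behave differently, and Akbulut \cite{Akbulut} confirmed this for a Mazur manifold. A.~Levine \cite{Levine} showed that the failure can persist in every homology ball with the given boundary. Hom, Stoffregen, and Zhou \cite{HSZ} then showed that the least genus of a spanning PL surface is unbounded. The story for spheres is parallel. Answering a question of Matsumoto \cite[Problem 4.25]{Kirby}, Levine and Lidman \cite{LL} constructed smooth $4$-manifolds that are homotopy equivalent to $S^2$ but do not deformation retract onto any PL sphere.

These results leave open the most basic form of the question. In a compact, simply connected $4$-manifold, is there any obstruction to embedding a disk or a sphere when no regularity is asked of the embedding? Special cases have been understood. Giffen \cite{Giffen} found a wild disk spanning Zeeman's curve, and his method, as developed by Ancel and Guilbault \cite{AG}, applies to manifolds with a single $1$-handle. Kim and Ruberman \cite{KR} found tame topological spines in one family of the Levine--Lidman examples. Hayden and Piccirillo \cite{HP} gave further manifolds with topological spines but no PL ones. In the opposite direction, Matsumoto and Venema \cite{MV} showed that Dehn's lemma can fail in a noncompact contractible $4$-manifold.

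Our main result is that there is no obstruction. Throughout, manifolds are topological unless they are called smooth, knots and links are tame, and an \emph{embedding} of a compact surface is any continuous injection.

\begin{theorem}\label{thm:disk}
Let $X$ be a compact, simply connected $4$-manifold. Every knot $K\subset\partial X$ bounds a properly embedded disk in $X$ that is locally flat away from one simple closed curve in its interior. Moreover, every map $D^2\to X$ that parametrizes $K$ on the boundary is homotopic, relative to the boundary, to such an embedding.
\end{theorem}

Every homology sphere bounds a contractible $4$-manifold, by work of Freedman. Hence every knot in every homology sphere bounds an embedded disk in a contractible $4$-manifold. This includes the knots of \cite{HSZ}, whose PL genus tends to infinity. We also obtain the corresponding statement for spheres.

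\begin{theorem}\label{thm:sphere}
Let $X$ be a compact, simply connected $4$-manifold, and let $\alpha_1,\dots,\alpha_k\in H_2(X;\Z)$. There are embedded disks $D_0,D_1,\dots,D_k\subset\Int X$, with a common boundary circle and with disjoint, locally flat interiors, such that the sphere $D_0\cup D_i$ represents $\alpha_i$ for $1\le i\le k$.

If $\partial X$ is nonempty and connected and the $\alpha_i$ form a basis, then $X$ strongly deformation retracts onto $D_0\cup\dots\cup D_k$. In particular, every compact $4$-manifold homotopy equivalent to $S^2$ strongly deformation retracts onto an embedded $2$-sphere.
\end{theorem}

For closed $X$, the existence of an embedded sphere in each class already follows from Freedman's classification; the new case is that of manifolds with boundary. Our surfaces may be wild along the exceptional circle, so we make no claim about tame spines in the sense of \cite{KR}. We do not know whether the circle can be replaced by a point.

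We prove both theorems by moving the problem into a contractible submanifold of a special kind. A \emph{cancelling handlebody} is a smooth, orientable $4$-manifold built from one $0$-handle, $g$ $1$-handles, and $g$ $2$-handles, in which the $i$th attaching circle is freely homotopic to the loop $x_i$ determined by the $i$th $1$-handle. Its handles thus cancel homotopically, though not necessarily geometrically, and it is contractible. Mazur manifolds are the case $g=1$. Theorems \ref{thm:disk} and \ref{thm:sphere} are deduced from the following result.

\begin{theorem}\label{thm:book}
Let $C$ be a cancelling handlebody, and let $K_1\cup\dots\cup K_k$ be a link in $\partial C$. There are an embedded disk $D_0\subset\Int C$ and embedded annuli $A_1,\dots,A_k\subset C$ such that
\[
\partial A_i=K_i\sqcup\partial D_0\qquad\text{and}\qquad A_i\cap\partial C=K_i.
\]
Any two of these $k+1$ surfaces meet exactly in $\partial D_0$, and each is locally flat away from $\partial D_0$.
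\end{theorem}

For $g=1$, Theorem \ref{thm:book} follows from the methods of Giffen and Ancel--Guilbault. Their construction makes the collar of $\partial(S^1\times B^3)$ spiral as it approaches the core circle, and it depends on there being only one circle direction. Two facts allow us to treat any number of $1$-handles.

\begin{enumerate}
\item Every cancelling handlebody is obtained by attaching a single $2$-handle to the mapping torus of a null-homotopic self-embedding $h$ of a $3$-dimensional handlebody $G$. The mapping torus supplies the one circle direction, and the original $1$-handles are absorbed into $G$.
\item The intersection $\bigcap_n h^n(G)$ is cell-like. By a theorem of Edwards and Miller \cite{EM}, collapsing it to a point produces a space whose product with $\R$ is a manifold. The spiralling construction therefore still yields a $4$-manifold, which Freedman's work identifies with the original one.
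\end{enumerate}

The theorems are proved in Section \ref{sec:main}. The spiralling construction is recalled and extended in Section \ref{sec:swirl}, and the mapping torus is constructed in Section \ref{sec:torus}.

\section{Embedding disks and spheres}\label{sec:main}

In this section we prove the theorems of the introduction, using the results of the two later sections. Write $\T=\R/\Z$. Given a map $f\colon M\to\T$ from a $3$-manifold, the \emph{winding number} of an oriented knot $J\subset M$ is the degree of $f|_J$. What we need from Sections \ref{sec:swirl} and \ref{sec:torus} is the following.

\begin{proposition}\label{prop:model}
For every cancelling handlebody $C$, there are a closed $3$-manifold $M$, a map $f\colon M\to\T$, and a compactification
\[
S=\big(M\times[0,\infty)\big)\sqcup\Theta
\]
of $M\times[0,\infty)$ by a circle $\Theta$, with these properties.
\begin{enumerate}
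\item $S$ is a compact $4$-manifold with boundary $M=M\times\{0\}$.
\item $S$ is homotopy equivalent to a circle, and every knot in $M$ of winding number $1$ generates $\pi_1(S)$.
\item If $J\subset M$ has winding number $1$, then $A_J=(J\times[0,\infty))\cup\Theta$ is an annulus with boundary $J\sqcup\Theta$.
\item $\partial C$ is obtained by surgery on a framed knot $Q\subset M$ of winding number $1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $h$ be the embedding provided by Proposition \ref{prop:torus}. In the notation of Section \ref{sec:swirl}, take $M=M_h$, $f=f_h$, and $S=\Swl(f_h)$. The four assertions are Proposition \ref{prop:manifold}, Lemma \ref{lem:homotopy}, Lemma \ref{lem:annulus}, and Proposition \ref{prop:torus}, respectively.
\end{proof}

We also use Freedman's classification of contractible $4$-manifolds.

\begin{theorem}[\cite{Freedman}; {\cite[9.3C and 11.1C]{FQ}}]\label{thm:contractible}
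Every homology $3$-sphere bounds a compact contractible $4$-manifold. Every homeomorphism between the boundaries of two compact contractible $4$-manifolds extends to a homeomorphism of the manifolds.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:book}]
Attach a $2$-handle to $S$ along the framed knot $Q$, and call the result $C^*$. By Proposition \ref{prop:model}, this is a compact contractible $4$-manifold whose boundary is homeomorphic to $\partial C$. By Theorem \ref{thm:contractible}, it is homeomorphic to $C$. It therefore suffices to construct the surfaces for an arbitrary link $K_1\cup\dots\cup K_k$ in $\partial C^*$. We are free to isotope the link, since an isotopy of $\partial C^*$ extends over a collar.

Orient the link, and move it off the surgery solid torus, so that it lies in $M$ and misses the attaching region of the handle. Sliding $K_i$ over the handle is an isotopy of the link in $\partial C^*$. It changes the winding number of $K_i$ by $1$ or by $-1$, as we choose, because $Q$ has winding number $1$. After a sequence of slides, every $K_i$ has winding number $1$.

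Now let $A_i=A_{K_i}$, and let $D_0$ be the union of $A_Q$ with the core of the $2$-handle. Then $D_0$ is a disk in $\Int C^*$ with boundary $\Theta$, and $A_i$ is an annulus from $K_i$ to $\Theta$. The knots $Q,K_1,\dots,K_k$ are disjoint, so their products with $[0,\infty)$ are disjoint. Thus any two of the surfaces meet exactly in $\Theta$. Away from $\Theta$, the surfaces consist of product annuli and the core of a handle, so they are locally flat there.
\end{proof}

The next lemma produces a cancelling handlebody inside a smooth manifold. It is a standard piece of handle theory, familiar from the proof of the cork theorem \cite{CFHS}.

\begin{lemma}\label{lem:handles}
Every smooth, compact, simply connected $4$-manifold $X$ with nonempty boundary is obtained from a cancelling handlebody by attaching $2$-handles and $3$-handles.
\end{lemma}

\begin{proof}
Choose a handle decomposition with one $0$-handle and no $4$-handles. Let $X_1$ be the union of the $0$- and $1$-handles, so that $\pi_1(\partial X_1)=\pi_1(X_1)$ is free on $x_1,\dots,x_g$. Since $\pi_1(X)=1$, each $x_i$ is a product of conjugates of attaching circles and their inverses. Introduce a cancelling pair of a $2$-handle and a $3$-handle. Slide the new $2$-handle over the original ones, once for each factor of the product, along bands that realize the conjugating elements. Its attaching circle then represents $x_i$. Do this for every $i$. The union of $X_1$ with the $g$ new $2$-handles is the required cancelling handlebody.
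\end{proof}

To treat manifolds that are not smooth, we use the following form of the theorems of Casson and Freedman.

\begin{theorem}[{\cite[Lecture I]{Casson}; \cite[Theorems 1.1, 3.1, and 5.1]{Freedman}}]\label{thm:casson}
Let $N$ be a smooth, simply connected $4$-manifold, not necessarily compact. Let $d_1,\dots,d_m$ be immersed disks in $N$ whose boundaries form a link in $\partial N$. Suppose that $d_i\cdot d_j=0$ for $i\ne j$, and that there are classes $\eta_j\in H_2(N)$ of even square with $d_i\cdot\eta_j=\delta_{ij}$. Then the $d_i$ are homotopic, relative to the boundary, to the first stages of disjoint, smoothly embedded six-stage Casson towers whose union has simply connected complement. The attaching circle of each tower bounds a locally flat disk inside that tower.
\end{theorem}

The assertion about the complement is the inductive hypothesis in Casson's construction, and holds at every finite stage. We recall also that a Casson tower is compact and is homotopy equivalent to a graph.

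\begin{lemma}\label{lem:smooth}
Let $X$ be a compact, simply connected $4$-manifold, and let $B\subset\Int X$ be a locally flat $4$-ball. There is a compact, simply connected, smoothable $4$-manifold $X'\subset X$ that contains $X\setminus\Int B$.
\end{lemma}

\begin{proof}
A compact connected $4$-manifold with trivial Kirby--Siebenmann invariant becomes smoothable after connected sum with copies of $S^2\times S^2$ \cite[8.6]{FQ}. This invariant is additive, and it is nonzero for the $E_8$ manifold. Hence there is a closed, simply connected manifold $U$ with even intersection form such that $X\#U$ is smoothable. Form the sum along $B$, and fix a smooth structure. The open punctured manifold $U^\circ\subset X\#U$ is then smooth and simply connected.

Choose a basis $\xi_1,\dots,\xi_m$ of $H_2(U^\circ)$ and a smooth ball $B_0\subset U^\circ$. Choose an $m$-component link in $\partial B_0$ with pairwise linking numbers $\xi_i\cdot\xi_j$. Its components bound immersed disks $d_i$ in $N=U^\circ\setminus\Int B_0$ which, when capped off in $B_0$, represent the classes $\xi_i$. By the choice of linking numbers, $d_i\cdot d_j=0$ for $i\ne j$. The basis dual to the $\xi_i$ supplies the classes $\eta_j$, so Theorem \ref{thm:casson} applies.

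Let $T\subset U^\circ$ be a smooth regular neighborhood of the union of $B_0$ and the resulting towers, and put
\[
X'=(X\#U)\setminus\Int T.
\]
This manifold is compact and smooth, and it contains $X\setminus\Int B$. Both $X\setminus\Int B$ and $U^\circ\setminus\Int T$ are simply connected, so $X'$ is as well.

It remains to embed $X'$ in $X$. Let $T_0\subset\Int T$ be the union of $B_0$ with tubular neighborhoods of the locally flat disks in the towers. A tower has trivial second homology, so the $2$-handles of $T_0$ represent the $\xi_i$. Thus $T_0$ is simply connected, $H_2(T_0)\to H_2(U)$ is an isomorphism, and $\partial T_0$ is a homology sphere. Using Theorem \ref{thm:contractible}, replace $T_0\subset U$ by a contractible manifold. The resulting closed manifold $U'$ is simply connected by van Kampen's theorem, and $H_2(U')=0$. Hence $U'\cong S^4$ \cite{Freedman}. The replacement does not affect $X'$, so $X'\subset X\#U'\cong X$, where the homeomorphism is the identity on $X\setminus\Int B$.
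\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disk}]
Every map of a disk into $X$ with boundary $K$ is homotopic, relative to the boundary, into $X\setminus\Int B$. By Lemma \ref{lem:smooth}, we may therefore replace $X$ by $X'$ and assume that $X$ and $K$ are smooth. Let $C\subset\Int X$ be given by Lemma \ref{lem:handles}, and let $X_2$ be the union of $C$ with the remaining $2$-handles. We include collars between successive stages. Since $C$ is contractible, $H_2(X)\cong H_2(X,C)$, and this group is generated by the cores of the remaining $2$-handles.

Viewed from $\partial X$, the cobordism $X\setminus\Int X_2$ consists of $1$-handles. After an isotopy, $K$ misses their attaching regions. This gives a smooth annulus from $K$ to a knot $K_2\subset\partial X_2$. After an isotopy in $\partial X_2$, the knot $K_2$ misses neighborhoods of the belt circles of the remaining $2$-handles. The annulus therefore continues to a smooth annulus
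\[
A\subset X\setminus\Int C
\]
from $K$ to a knot $K'\subset\partial C$. Apply Theorem \ref{thm:book} to $K'$. Then $A\cup A_1\cup D_0$ is a properly embedded disk with boundary $K$, and it is locally flat away from $\partial D_0$.

Finally, we adjust the homotopy class. We may prolong the isotopy of $K_2$ so that it passes once more through a chosen belt circle, with either sign. The trace of an isotopy is embedded, so $A$ remains embedded. The class of the resulting disk in $H_2(X,K)$ changes by plus or minus the class of the corresponding core. We can thus realize every class in $H_2(X,K)$ whose boundary is $[K]$. By the Hurewicz theorem, this class determines the homotopy class relative to the boundary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
For the first assertion, we may remove an open ball to ensure that $\partial X\ne\emptyset$. In Lemma \ref{lem:smooth}, the map $H_2(X')\to H_2(X)$ is onto, so we may also assume that $X$ is smooth. Choose $C\subset\Int X$ as above, and write each $\alpha_i\in H_2(X,C)$ as a linear combination of cores of $2$-handles. Represent all the terms by disjoint, suitably oriented parallel copies of the cores. Join the copies belonging to each $\alpha_i$ by disjoint bands in $\partial C$, and push the interiors of the bands off $C$. If $\alpha_i=0$, use a small trivial disk instead.

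We obtain disjoint smooth disks $\Delta_1,\dots,\Delta_k$ in $\Int X\setminus\Int C$. They meet $C$ exactly in their boundaries, and $\Delta_i$ represents $\alpha_i\in H_2(X,C)$. Apply Theorem \ref{thm:book} to the link $\bigcup\partial\Delta_i$, and set $D_i=\Delta_i\cup A_i$. The sphere $D_0\cup D_i$ agrees with $\Delta_i$ outside $C$, so it represents $\alpha_i$.

The union $W=D_0\cup\dots\cup D_k$ is homeomorphic to a polyhedron that is homotopy equivalent to a wedge of $k$ spheres. If the original manifold $X$ has nonempty connected boundary, then $H_3(X)=H_4(X)=0$ by duality. If, in addition, the $\alpha_i$ form a basis, then $W\hookrightarrow X$ is a homology isomorphism of simply connected compact absolute neighborhood retracts (ANRs). It is therefore a homotopy equivalence. The inclusion of a closed ANR in an ANR is a cofibration, so $W$ is a strong deformation retract of $X$. The last assertion is the case $k=1$, since a compact $4$-manifold homotopy equivalent to $S^2$ has nonempty connected boundary by duality.
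\end{proof}

\section{Preliminaries on mapping swirls}\label{sec:swirl}

We begin with the mapping swirl of Ancel and Guilbault \cite{AG}, which formalizes Giffen's shift-spinning construction. The definition and the idea of Lemma \ref{lem:annulus} come from these sources. We then show that the swirl is a manifold for the maps we need.

Let $M$ be a closed $3$-manifold, and let $f\colon M\to\T$ be continuous. Define
\[
\theta\colon M\times[0,\infty)\to\T,\qquad \theta(m,r)=r-f(m).
\]
Let $cM=(M\times[0,\infty])/(M\times\{\infty\})$ be the cone on $M$, with vertex $v$. The \emph{mapping swirl} of $f$ is
\[
\Swl(f)=\operatorname{graph}(\theta)\cup(\{v\}\times\T)\subset cM\times\T.
\]
This subset is closed, so it is compact and metrizable. We identify the graph with $M\times[0,\infty)$, and we identify $\Theta=\{v\}\times\T$ with $\T$. Projection extends $\theta$ to a retraction $\Swl(f)\to\Theta$. A sequence $(m_i,r_i)$ converges to $t\in\Theta$ if and only if
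\begin{equation}\label{eq:limit}
r_i\to\infty\qquad\text{and}\qquad\theta(m_i,r_i)\to t.
\end{equation}

\begin{lemma}\label{lem:annulus}
If the knot $J\subset M$ has winding number $1$, then the subspace $A_J=(J\times[0,\infty))\cup\Theta$ of $\Swl(f)$ is an annulus with boundary $J\sqcup\Theta$.
\end{lemma}

\begin{proof}
Parametrize $J$ by $s\in\R/\Z$, and lift $f|_J$ to a function $F\colon\R\to\R$ with $F(s+1)=F(s)+1$. Define $\Psi\colon\R^2\to\R^2$ by
\[
\Psi(s,r)=(t,\sigma)=\big(r-F(s),\ r-F(s)+s\big).
\]
Although $F$ need not be monotone, $\Psi$ is a homeomorphism. Its inverse is given by $s=\sigma-t$ and $r=t+F(\sigma-t)$. Replacing $s$ by $s+1$ replaces $(t,\sigma)$ by $(t-1,\sigma)$. Hence $\Psi$ descends to a homeomorphism
\[
J\times\R\longrightarrow\T\times\R.
\]
Its first coordinate is $\theta$, and its second coordinate differs from $r$ by the bounded function $s-F(s)$.

Send $t\in\Theta$ to $(t,\infty)$. By \eqref{eq:limit}, this extends $\Psi|_{J\times[0,\infty)}$ to an embedding of the compact set $A_J$ in $\T\times(-\infty,\infty]$. The image contains $\T\times[c,\infty]$ for large $c$. Thus $A_J$ is a compact surface with boundary $J\sqcup\Theta$. Its interior is $J\times(0,\infty)$, so it is an annulus.
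\end{proof}

\begin{lemma}\label{lem:homotopy}
If $\Swl(f)$ is a manifold, then $\theta\colon\Swl(f)\to\Theta$ is a homotopy equivalence. In particular, a knot in $M\times\{0\}$ of winding number $1$ generates the fundamental group.
\end{lemma}

\begin{proof}
For $R\ge0$, define a self-map $p_R$ of $\Swl(f)$ by
\[
p_R(m,r)=(m,\max\{r,R\}),\qquad p_R|_\Theta=\mathrm{id}.
\]
These maps vary continuously with $R$, and $p_0$ is the identity. Regard $\theta$ as a self-map of $\Swl(f)\subset cM\times\T$. The maps $p_R$ and $\theta\circ p_R$ have the same $\T$-coordinate, and their $cM$-coordinates converge uniformly to $v$ as $R\to\infty$. Sufficiently close maps into a compact manifold are homotopic. For large $R$ we therefore have
\[
\mathrm{id}\simeq p_R\simeq\theta\circ p_R\simeq\theta.
\]
This proves the first statement. The second follows because $\theta=-f$ on $M\times\{0\}$.
\end{proof}

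Now let $G$ be an orientable $3$-dimensional handlebody, and let $h\colon G\to\Int G$ be a smooth embedding. The manifold $G_h=G\setminus\Int h(G)$ has the two boundary components $\partial G$ and $h(\partial G)$. Glue them together to form the closed $3$-manifold
\[
M_h=G_h\big/\big(x\sim h(x)\text{ for }x\in\partial G\big).
\]
Choose a continuous function $u\colon G_h\to[0,1]$ with $u^{-1}(0)=\partial G$ and $u^{-1}(1)=h(\partial G)$. It induces a map $f_h\colon M_h\to\T$. The winding number of a knot in $M_h$ is its algebraic intersection number with the image of $\partial G$.

Recall that a compact subset of $\R^3$ is \emph{cell-like} if it is nonempty and contracts to a point in each of its neighborhoods. We need the case of a single nondegenerate element in the theorem of Edwards and Miller.

\begin{theorem}[\cite{EM}]\label{thm:EM}
If $Z\subset\R^3$ is cell-like, then $(\R^3/Z)\times\R$ is homeomorphic to $\R^4$.
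\end{theorem}

\begin{proposition}\label{prop:manifold}
If $h\colon G\to G$ is null-homotopic, then $\Swl(f_h)$ is a compact $4$-manifold with boundary $M_h\times\{0\}$.
\end{proposition}

\begin{proof}
We must show that each point of $\Theta$ has a Euclidean neighborhood. Embed $G$ in $\R^3$, and put
\[
Z=\bigcap_{n\ge0}h^n(G).
\]
Since $h^{n+1}(G)\subset\Int h^n(G)$, the sets $\Int h^n(G)$ form a neighborhood basis for $Z$. Each inclusion $h^{n+1}(G)\to h^n(G)$ is a copy of $h$, and so is null-homotopic. Hence $Z$ is cell-like.

We have $G\setminus Z=\bigcup_{n\ge0}h^n(G_h)$. Define $u\colon G\setminus Z\to[0,\infty)$ and $q\colon G\setminus Z\to M_h$ by
\[
u(h^n(x))=u(x)+n,\qquad q(h^n(x))=[x]\qquad(x\in G_h).
\]
These formulas agree on overlaps. They identify $G\setminus Z$ with one half of the infinite cyclic cover of $M_h$. In particular, $(q,u)$ restricts to a homeomorphism
\begin{equation}\label{eq:cover}
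\Int G\setminus Z\longrightarrow\{(m,y)\in M_h\times(0,\infty): f_h(m)\equiv y \bmod 1\}.
\end{equation}
Also, $\{u>n\}\cup Z=\Int h^n(G)$. Thus a sequence $x_i\in G\setminus Z$ converges to the point $[Z]$ of $G/Z$ exactly when $u(x_i)\to\infty$.

Let $I\subset(0,\infty)$ be an open interval of length $1/2$. Define
\[
\Phi\colon\big((\Int G)/Z\big)\times I\longrightarrow\Swl(f_h)
\]
by
\[
\Phi(x,t)=\big(q(x),\,u(x)+t\big)\quad\text{for }x\notin Z,
\qquad
\Phi([Z],t)=(t\bmod 1)\in\Theta.
\]
Then $\theta(\Phi(x,t))\equiv t \bmod 1$.

On the open subset of $\Swl(f_h)$ where $\theta$ lies in the image of $I$, let $\tilde\theta$ be the lift of $\theta$ with values in $I$. Let $O$ be the open set on which $r>\tilde\theta$, where we set $r=\infty$ on $\Theta$. For $(m,r)\in O\setminus\Theta$ we have $r-\tilde\theta\equiv f_h(m) \bmod 1$. By \eqref{eq:cover}, $\Phi$ is a bijection onto $O$, and away from $\Theta$ it has the continuous inverse
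\[
(m,r)\longmapsto\big((q,u)^{-1}(m,\,r-\tilde\theta),\ \tilde\theta\,\big).
\]
Finally, for $x_i\notin Z$, the sequence $(x_i,t_i)$ converges to $([Z],t)$ if and only if $u(x_i)\to\infty$ and $t_i\to t$. By \eqref{eq:limit}, this holds if and only if $\Phi(x_i,t_i)\to\Phi([Z],t)$. So $\Phi$ is a homeomorphism onto $O$.

The domain of $\Phi$ is open in $(\R^3/Z)\times\R$, which is $\R^4$ by Theorem \ref{thm:EM}. As $I$ varies, the sets $O$ cover $\Theta$.
\end{proof}

For example, if $G$ is a ball, then $M_h=S^1\times S^2$, and we are in Giffen's setting. If $h$ is the Whitehead embedding of a solid torus, then $Z$ is the Whitehead continuum.

\section{Mapping tori of handlebody embeddings}\label{sec:torus}

In this section we express the boundary of a cancelling handlebody as a surgery on one of the manifolds $M_h$, which completes the proof of Proposition \ref{prop:model}. All constructions are smooth, and we round corners without comment.

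Let $C$ be a cancelling handlebody. Write the union of its $0$- and $1$-handles as
\[
X_1=G\times[0,1],
\]
where $G$ is a $3$-dimensional handlebody of genus $g$. Let $R=R_1\cup\dots\cup R_g$ be the framed attaching link in $\partial X_1$. The inclusions of $G\times\{0\}$ and $G\times\{1\}$ into $\partial X_1$ induce isomorphisms on fundamental groups.

Choose a disk $E\subset\partial G$ and disjoint, properly embedded, oriented arcs $a_1,\dots,a_g\subset G$ with endpoints in $E$. We choose them so that $G$ is a regular neighborhood of $E\cup\bigcup a_i$, and so that $a_i$ represents $x_i$ when the contractible set $E$ is used as a basepoint.

Take a second copy $H=G\times[1,2]$ of the $1$-handlebody, and set
\[
P=(G\times\{1,2\})\cup(E\times[1,2])\subset\partial H.
\]
The disks $a_i\times[1,2]$ have as their boundaries a link $\Lambda=\Lambda_1\cup\dots\cup\Lambda_g$ in $P$, and they determine a framing of it. Since $G$ is obtained from a collar on $E$ by attaching $1$-handles with cores $a_i$, the manifold $H$ is obtained from a collar on $P$ by attaching $2$-handles along $\Lambda$. Consequently, for every embedding $e\colon P\to\partial X_1$,
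\begin{equation}\label{eq:glue}
X_1\cup_e H\ \cong\ X_1\cup\big(\text{$2$-handles along the framed link }e(\Lambda)\big).
\end{equation}

\begin{lemma}\label{lem:position}
After an isotopy of $R$, there are an embedding $e\colon P\to\partial X_1$ and a null-homotopic embedding $h\colon G\to\Int G$ such that $e(\Lambda)=R$ as framed links, and
\[
e(x,1)=(x,1),\qquad e(x,2)=(h(x),0)\qquad\text{for all }x\in G.
\]
\end{lemma}

\begin{proof}
In this proof we identify $G$, $E$, and $a_i$ with their copies at level $1$ in $\partial X_1$.

We first arrange that $R_i$ contains $a_i$. Since $R_i$ is freely homotopic to $x_i$, there is a path from a point $q_i\in R_i$ to the initial point of $a_i$ that bases $R_i$ so as to represent exactly $x_i$. Take these paths to be disjoint and embedded. Drag a short subarc of $R_i$ beginning at $q_i$ along the $i$th path. Then stretch it along $a_i$, keeping its initial point fixed. This is an isotopy of $g$ disjoint arcs, so it extends to an ambient isotopy of $\partial X_1$, which carries the rest of $R$ along. Afterwards
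\[
R_i=a_i\cup c_i
\]
for an arc $c_i$, and the based loop $a_i\cdot c_i$ represents $x_i$. The arc $a_i$ also represents $x_i$. Therefore $c_i$, closed up in $E$, is null-homotopic in $\partial X_1$.

Next we move the arcs $c_i$ out of $G$. Choose a tree in $E$ containing the endpoints of all the $a_i$. We may assume that the interiors of the $c_i$ miss this tree, and that the $c_i$ leave $E$ on the side away from $G$. A thin regular neighborhood in $G$ of the union of the tree and the $a_i$ then meets $R$ only in the $a_i$. Expand this neighborhood to all of $G$ by an ambient isotopy that fixes the tree and the $a_i$. The $c_i$ become disjoint, properly embedded arcs in
\[
G'=\partial X_1\setminus\Int G=(G\times\{0\})\cup(\partial G\times[0,1]),
\]
with endpoints in $E$.

Let $G''$ be a regular neighborhood of $E\cup\bigcup c_i$ in $G'$ that meets $\partial G'$ in $E$. It is a collar on $E$ with $1$-handles whose cores are the $c_i$. The manifold
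\[
P'=(E\times[1,2])\cup(G\times\{2\})
\]
has the same description, with the arcs $\Lambda_i\cap P'$ in place of the $c_i$. Hence there is a diffeomorphism $P'\to G''$ that is the identity on $E$ and carries $\Lambda_i\cap P'$ to $c_i$. Together with the identity of $G$, it defines an embedding $e\colon P\to\partial X_1$ with $e(\Lambda_i)=R_i$. A full twist in the $i$th $1$-handle of $P'$ changes the framing of $e(\Lambda_i)$ by $\pm1$, so we can match the given framings.

The set $e(G\times\{2\})$ is a compact subset of $\Int G'$, and $\partial G\times[0,1]$ is a collar of $\partial G'$. An isotopy of $G'$ that fixes its boundary therefore moves $e(G\times\{2\})$ into $(\Int G)\times\{0\}$. Apply this isotopy to both $e$ and $R$. The formula $e(x,2)=(h(x),0)$ now defines an embedding $h\colon G\to\Int G$.

The arc $h(a_i)\times\{0\}$, closed up in $h(E)\times\{0\}$, is freely homotopic in $G''$ to the reverse of $c_i$, closed up in $E$. It is thus null-homotopic in $\partial X_1$, and hence in $G\times\{0\}$. So $h$ kills each generator of $\pi_1(G)$. Since $G$ is aspherical, $h$ is null-homotopic.
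\end{proof}

\begin{proposition}\label{prop:torus}
Every cancelling handlebody $C$ is obtained by attaching one $2$-handle to the mapping torus of a null-homotopic embedding $h\colon G\to\Int G$. In particular, $\partial C$ is obtained by surgery on a framed knot $Q\subset M_h$. This knot can be oriented to have winding number $1$.
\end{proposition}

\begin{proof}
By \eqref{eq:glue} and Lemma \ref{lem:position}, we have $C\cong X_1\cup_e H$. The gluing region $P$ is a properly embedded hypersurface in $C$, so $E\times\{3/2\}\subset P$ is a properly embedded disk in $C$. Let $V$ be the exterior of this disk. Then $C$ is obtained from $V$ by attaching a $2$-handle with this disk as its cocore. Let $Q\subset\partial V$ be the framed attaching circle.

Removing the disk cuts the tube $E\times[1,2]$ that joins the two copies of $G$ in $P$. Thus $V$ is the union of $X_1$ and $H$, glued by $e$ along $G\times\{1,2\}$ only. By the formulas in Lemma \ref{lem:position},
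\[
V\cong\big(G\times[0,2]\big)\big/\big((x,2)\sim(h(x),0)\big),
\]
which is the mapping torus of $h$. Its boundary is
\[
\partial V=(G_h\times\{0\})\cup(\partial G\times[0,2]),
\]
where the product region joins $\partial G$ to $h(\partial G)$ by means of $h$. Absorbing this region into a collar identifies $\partial V$ with $M_h$.

The second coordinate gives a map $V\to\R/2\Z$ that is onto on first homology. Since $H_1(C)=0$, the class of $Q$ generates $H_1(V)$, so this map has degree $\pm1$ on $Q$. That degree is the algebraic intersection number of $Q$ with $\partial G\times\{1\}$ in $\partial V$. Hence $Q$ has winding number $\pm1$ in $M_h$, and we orient it so that the sign is positive.
\end{proof}

\begin{thebibliography}{CFHS96}

\bibitem[Akb91]{Akbulut}
S.~Akbulut, \emph{A solution to a conjecture of Zeeman}, Topology \textbf{30} (1991), 513--515.

\bibitem[AG96]{AG}
F.~D. Ancel and C.~R. Guilbault, \emph{Mapping swirls and pseudo-spines of compact 4-manifolds}, Topology Appl. \textbf{71} (1996), 277--293.

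\bibitem[Cas86]{Casson}
A.~J. Casson, \emph{Three lectures on new infinite constructions in 4-dimensional manifolds}, \`A la recherche de la topologie perdue, Progr. Math., vol.~62, Birkh\"auser, 1986, pp.~201--244.

\bibitem[CFHS96]{CFHS}
C.~L. Curtis, M.~H. Freedman, W.-C. Hsiang, and R.~Stong, \emph{A decomposition theorem for $h$-cobordant smooth simply-connected compact 4-manifolds}, Invent. Math. \textbf{123} (1996), 343--348.

\bibitem[EM76]{EM}
R.~D. Edwards and R.~T. Miller, \emph{Cell-like closed-0-dimensional decompositions of $R^3$ are $R^4$ factors}, Trans. Amer. Math. Soc. \textbf{215} (1976), 191--203.

\bibitem[Fre82]{Freedman}
M.~H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem[FQ90]{FQ}
M.~H. Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton Mathematical Series, vol.~39, Princeton University Press, 1990.

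\bibitem[Gif]{Giffen}
C.~H. Giffen, \emph{Disciplining dunce hats in 4-manifolds}, unpublished manuscript.

\bibitem[HP19]{HP}
K.~Hayden and L.~Piccirillo, \emph{The trace embedding lemma and spinelessness}, arXiv:1912.13021.

\bibitem[HSZ23]{HSZ}
J.~Hom, M.~Stoffregen, and H.~Zhou, \emph{PL-genus of surfaces in homology balls}, arXiv preprint, 2023.

\bibitem[KR19]{KR}
H.~J. Kim and D.~Ruberman, \emph{Topological spines of 4-manifolds}, arXiv:1905.03608.

\bibitem[Kir97]{Kirby}
R.~Kirby (ed.), \emph{Problems in low-dimensional topology}, Geometric topology (Athens, GA, 1993), AMS/IP Stud. Adv. Math., vol.~2.2, Amer. Math. Soc., 1997, pp.~35--473.

\bibitem[Lev16]{Levine}
A.~S. Levine, \emph{Nonsurjective satellite operators and piecewise-linear concordance}, Forum Math. Sigma \textbf{4} (2016), e34.

\bibitem[LL19]{LL}
A.~S. Levine and T.~Lidman, \emph{Simply connected, spineless 4-manifolds}, Forum Math. Sigma \textbf{7} (2019), e14.

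\bibitem[MV79]{MV}
Y.~Matsumoto and G.~A. Venema, \emph{Failure of the Dehn lemma on contractible 4-manifolds}, Invent. Math. \textbf{51} (1979), 205--218.

\bibitem[Zee64]{Zeeman}
E.~C. Zeeman, \emph{On the dunce hat}, Topology \textbf{2} (1964), 341--358.

\end{thebibliography}

\end{document}
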